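\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\proofend}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\gf}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}
\newcommand{\topic}[1]{\bigskip\noindent{\bf #1}\par\smallskip\noindent}
\newcommand{\pf}[1]{\medskip\noindent{\it #1:}}

\begin{document}

\title{The aperiodic energy levels of a Hamiltonian system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is known that almost every energy level near a displaceable hypersurface carries a closed characteristic. We obtain the following results on the exceptional levels.
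\begin{itemize}
\item Their closure has measure zero. This holds whenever the Hofer--Zehnder capacity is finite.
\item In closed manifolds and in $\R^{2n}$ they satisfy the Beurling--Carleson condition. This disproves a conjecture of Ginzburg.
\item On a torus they can form any compact set of box dimension zero, and zero cannot be replaced by a larger number.
\end{itemize}
The first two results start from the observation that the pairs (energy, period) of the closed orbits form a set of dimension at most one in the plane.
\end{abstract}

\maketitle

\section{Results}

\noindent
Let $(M,\omega)$ be a symplectic manifold of dimension $2n$. Smooth means $C^\infty$. Let $S\subset M\setminus\partial M$ be a closed connected orientable hypersurface. A {\it thickening} is a diffeomorphism
\[
\psi\colon S\times I\to U\subset M
\]
onto an open set, where $I$ is an open interval. Its {\it levels} are the hypersurfaces $S_\eps=\psi(S\times\{\eps\})$. We put
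\begin{align*}
Z(\psi)&=\{\eps\in I\mid S_\eps\text{ carries no closed characteristic}\},\\
Z^\circ(\psi)&=\{\eps\in I\mid S_\eps\text{ carries no contractible closed characteristic}\}.
\end{align*}
Closed characteristics and periodic orbits may be multiply covered, periods need not be minimal, and contractible means contractible in $M$. Clearly $Z(\psi)\subset Z^\circ(\psi)$.

A set $A\subset M$ is {\it displaceable} if a compactly supported Hamiltonian diffeomorphism moves it off itself. It is {\it stably displaceable} if $A\times S^1$ is displaceable in $M\times T^*S^1$. We call a smooth function {\it slow} if its Hessian vanishes at all its critical points and its Hamiltonian flow has no non-constant contractible periodic orbit of period $\le1$. Let $c(U)$ be the supremum of $\max F$ over the slow functions $F\ge0$ which have compact support in $U$ and are maximal on an open set. Thus $c(U)$ is at most the $\pi_1$-sensitive Hofer--Zehnder capacity of $U$ in $M$. The main theorem of this paper is the following.

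\begin{theorem}\label{t:main}
Let $\psi\colon S\times I\to U$ be a thickening in any symplectic manifold, with $c(U)<\infty$. Then the closure of $Z^\circ(\psi)$ has measure zero. In other words, $S_\eps$ carries a contractible closed characteristic for all $\eps$ in an open subset of $I$ of full measure.
\end{theorem}

The theorem and its proof remain valid if ``contractible'' is deleted from both the conclusion and the definition of $c(U)$.

\begin{corollary}\label{c:main}
Contractible closed characteristics exist on an open set of levels of full measure in each of the following families.
\begin{itemize}
\item[(i)] A stably displaceable thickening in a tame symplectic manifold.
\item[(ii)] The non-empty levels of a smooth proper function on $\R^{2n}$.
\item[(iii)] The levels of energy in $]0,d[$ of the flow of a non-zero magnetic field on a closed connected Riemannian manifold. Here $d>0$ is the supremum of the energies whose sublevel set is stably displaceable.
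\end{itemize}
\end{corollary}

Frauenfelder and Schlenk \cite[Theorem 1.1]{FS} showed that the complement of $Z^\circ(\psi)$ is dense if $U$ is displaceable. By the almost existence theorem of Struwe and Hofer--Zehnder \cite{St,HZ,MaS}, the set $Z^\circ(\psi)$ has measure zero if the capacity is finite. Schlenk \cite{Sch} proved that the capacity is finite for stably displaceable subsets of tame manifolds; see \cite{U,Su} for sharp bounds. The input used in \cite{FS} is the length minimizing theorem of \cite{MS}. It gives $c(U)<\infty$ for displaceable $U$ in every manifold in which it is available, by \eqref{e:short} below, so Theorem~\ref{t:main} applies wherever the argument of \cite{FS} does.

Later work has given other proofs of almost existence \cite{FH} and, in $\R^4$, a second orbit on almost every level \cite{Pr}. For magnetic orbits on every low level see \cite{ABM}. To our knowledge, measure zero has remained the best general bound on the size of the exceptional set. Ginzburg \cite{G3} singled out its sharpness as a central open problem, and asked whether the aperiodic values can be dense or can form a Cantor set. Theorem~\ref{t:main} answers the first question in the negative. The next three results describe more closely which sets occur.

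\topic{1. A quantitative bound}
A compact set of real numbers is a {\it Beurling--Carleson set} if it has measure zero and the lengths $\ell_j$ of its gaps satisfy $\sum\ell_j\log(1/\ell_j)<\infty$. Equivalently, the logarithm of the distance to the set is locally integrable.

\begin{theorem}\label{t:BC}
Let $M=P\times\R^{2k}$, where $k\ge0$ and $P$ is a closed symplectic manifold, possibly a point. For every displaceable thickening $\psi$ in $M$ and every $[a,b]\subset I$,
\[
\int_a^b\log^+\frac1{\dist(\eps,Z^\circ(\psi))}\,d\eps\,<\,\infty .
\]
\end{theorem}

Ginzburg conjectured in \cite[Section 3.2]{G2} that for $2n\ge6$ and every compact set $K\subset\;]0,\infty[$ of measure zero there is a smooth function on $\R^{2n}$, isotopic to a positive definite quadratic form, which has no periodic orbit with energy in $K$. By Theorem~\ref{t:BC} this fails already for the countable set $K=\{1\}\cup\{1+1/\log j\mid j\ge2\}$.

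\topic{2. Cantor sets of aperiodic levels}
Smooth hypersurfaces without closed characteristics exist in $\R^{2n}$ for $2n\ge6$ by the work of Ginzburg and Herman, see \cite{G1,He}, and in $\R^4$ by \cite{GMPR}. These constructions treat one level at a time. One might therefore hope that the exceptional set is always discrete, or at least countable. This is false. Here and below, box dimension means upper box dimension.

\begin{theorem}\label{t:cantor}
For $n\ge3$ there is a constant symplectic form on $T^{2n}$ with the following property. For every non-empty compact set $K\subset\R$ of box dimension zero there is a displaceable thickening $\psi$ with $Z(\psi)=Z^\circ(\psi)=K$. In the standard $T^4$ there is one with $Z^\circ(\psi)=K$.
\end{theorem}

An example is the Cantor set of all sums $\sum_{j\ge1}e_j2^{-j^2}$ with $e_j\in\{0,1\}$. The construction combines Zehnder's torus \cite{Ze} with a pair of traps of opposite drift, as in the plugs of \cite{G1,He}.

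\topic{3. Dimension zero is the threshold}
Theorem~\ref{t:cantor} does not extend to all sets of dimension at most $d$, however small $d>0$ is. Indeed, almost existence holds with respect to very thin measures, simultaneously for all Hamiltonians.

\begin{theorem}\label{t:random}
For every $(M,\omega)$ and every $d>0$ there is a probability measure $\mu$ on $[0,1]$, whose support has box dimension at most $d$, such that $\mu(Z^\circ(\psi))=0$ for every thickening $\psi$ in $M$ with $c(U)<\infty$.
\end{theorem}

Two questions remain open. We do not know whether some sets of positive dimension occur as $Z^\circ(\psi)$ for displaceable $\psi$, and we do not know whether Cantor sets occur in $\R^{2n}$.

\section{Proofs}

\noindent
Given a thickening, let $H\colon U\to I$ be the function equal to $\eps$ on $S_\eps$. Define $X$ by $\omega(X,\cdot)=-dH$, let $\gf^t$ be its flow, and write $Z^\circ=Z^\circ(\psi)$. Fix $[a,b]\subset I$. Since $X$ has no zeros, there is $t_0\in\;]0,1[$ such that no vector field sufficiently $C^0$-close to $X$ has a periodic orbit of period $\le t_0$ near $H^{-1}[a,b]$. A limit of contractible periodic orbits of bounded period is again such an orbit. Hence:
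\begin{itemize}
\item[$(*)$] If $\eps\in Z^\circ$ and $T>0$, then the levels sufficiently close to $S_\eps$ carry no contractible periodic orbit of period $\le T$.
\end{itemize}
The letter $C$ denotes constants which may change from line to line.

We begin with two lemmas. The first is proved by the method of Yomdin's quantitative Sard theorem \cite{Y}. Set
\[
\Gamma_T=\{(\eps,t)\in[a,b]\times[0,T]\mid \gf^t\text{ has a fixed point on }S_\eps\}.
\]

\begin{lemma}\label{l:area}
For every $\alpha\in\;]0,1[$ there is $C$ such that for all $T\ge1$ and $0<r\le1$ the $r$-neighbourhood of $\Gamma_T$ has area at most $e^{CT}r^\alpha$.
\end{lemma}

\pf{Proof}
Choose $k$ with $2n/(k+1)\le1-\alpha$ and write $r=\rho^{k+1}$. The sign $\lesssim$ means $\le$ up to a factor $e^{CT}$. We may assume that $\rho\le e^{-C_0T}$ for a large fixed $C_0$, since otherwise the claim is trivial.

Cover $H^{-1}[a,b]$ by finitely many compact cubes lying in Darboux charts in which $H=x_1$. By Gronwall's inequality, the derivatives of order $\le k+1$ of $\Phi(x,t)=\gf^t(x)$ are $\lesssim1$ for $|t|\le T+1$. Cover the products of these cubes with $[0,T]$ by $\lesssim\rho^{-2n-1}$ small cubes of side $\rho$. Consider a small cube containing a solution of $\gf^t(x)=x$, and let $Q$ be the concentric cube of side $3\rho$. On $Q$ the difference $\Theta=\Phi-x$ is defined in the chart. Since $\Phi^*\omega=\omega+dH\wedge dt$, the form $dx_1\wedge dt$ is a linear combination, with fixed constant coefficients, of the forms $d\Theta_i\wedge dx_j$ and $d\Theta_i\wedge d\Theta_j$.

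Let $\tilde\Theta$ be the Taylor polynomial of $\Theta$ of degree $k$ at the centre of $Q$. Then $|\Theta-\tilde\Theta|\lesssim\rho^{k+1}$. Replacing $\Theta$ by $\tilde\Theta$ in the linear combination changes it by a $2$-form whose coefficients are $\lesssim\rho^k$. For a suitable $\delta\lesssim\rho^{k+1}$, every point within distance $r$ of a zero of $\Theta$ in the small cube lies in
\[
A=\{(x,t)\in Q\mid|\tilde\Theta(x,t)|\le\delta\}.
\]
So the $r$-neighbourhood of $\Gamma_T$ is covered by the sets $\pi(A)$, where $\pi(x,t)=(x_1,t)$.

Let $\sigma\colon\pi(A)\to A$ select the lexicographically smallest point of each fibre. This map is semialgebraic, of complexity bounded in terms of $n$ and $k$. It is therefore $C^1$ outside a closed null set, and for polynomials $u,v$ of degree $\le k$ each fibre of $(u,v)\circ\sigma$ has at most $N=N(n,k)$ isolated points; see \cite{BCR}. The area formula gives
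\[
\int_{\pi(A)}|\sigma^*(du\wedge dv)|\le N\,\osc_Au\;\osc_Av .
\]
We apply this to the coordinates and to the components of $\tilde\Theta$, and obtain
\[
\operatorname{area}\pi(A)=\int_{\pi(A)}|\sigma^*(dx_1\wedge dt)|\lesssim\delta\rho+\delta^2+\rho^k\rho^2\lesssim\rho^{k+2}.
\]
The sum over all small cubes is $\lesssim\rho^{k+1-2n}\le r^\alpha$.
\proofend

The second lemma is a form of the monotonicity argument of \cite{St,HZ}. Let $V\subset M$ be open, connected and relatively compact, with $c(V)<\infty$. Let $\mathcal H(V,a,b)$ be the set of smooth functions $H$ on $M$ such that $H(V)\supset[a,b]$ and $V\cap H^{-1}[a,b]$ is compact. Until the end of the proof of the lemma, all sets are taken in $V$. For $a<\eps<b$ let $c_H(\eps)$ be the supremum of the numbers $m\ge0$ for which there is a slow function $F\colon V\to[0,m]$ with
\[
\min F=0,\qquad F=m\text{ on }\{H\ge\eps\},\qquad\supp F\cap\{H\le\eps\}\text{ compact}.
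\]
Put $c_H(\eps)=0$ for $\eps\le a$ and $c_H(\eps)=2c(V)$ for $\eps\ge b$.

\begin{lemma}\label{l:cap}
Let $H,H'\in\mathcal H(V,a,b)$.
\begin{itemize}
\item[(i)] $0\le c_H\le2c(V)$.
\item[(ii)] If $\sup_V|H-H'|\le\delta<b-a$, then $c_H(\eps)\le c_{H'}(\eps+\delta)$ for all $\eps$. In particular, $c_H$ is non-decreasing.
\item[(iii)] Let $a<\eps_1<\eps_2<b$. If $G\colon V\to[0,m']$ is slow, vanishes on $\{H\le\eps_1\}$ and equals $m'$ on $\{H\ge\eps_2\}$, then $c_H(\eps_2)\ge c_H(\eps_1)+m'$.
\end{itemize}
\end{lemma}

\pf{Proof}
(i) Let $F$ be as in the definition, with $m>0$. Take a bump function $g\ge0$ supported in $]0,m[$, with $|g'|\le1$, with $g''=0$ wherever $g'=0$, and with a plateau at its maximum, which is close to $m/2$. Then $g\circ F$ competes in the definition of $c(V)$. It attains $\max g$ because $V$ is connected.

(ii) By (i) we may assume that $a<\eps$ and $\eps+\delta<b$. A function $F$ admitted for $(H,\eps)$ is then admitted for $(H',\eps+\delta)$. Indeed, $\{H'\ge\eps+\delta\}\subset\{H\ge\eps\}$, and the closed set $\supp F\cap\{H'\le\eps+\delta\}$ lies in the union of the compact sets $\supp F\cap\{H\le\eps\}$, $H^{-1}[a,b]$ and $H'^{-1}[a,b]$.

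(iii) If $F$ is admitted for $\eps_1$, then the open sets $\{dF\ne0\}$ and $\{dG\ne0\}$ are disjoint. So $F+G$ is slow, and it is admitted for $\eps_2$.
\proofend

For a thickening with $c(U)<\infty$ we choose $V$ with $\psi(S\times[a,b])\subset V\Subset U$ and extend $H|_V$ smoothly to $M$. Then $H\in\mathcal H(V,a,b)$. We can take for $V$ a finite union of members of a fixed countable base of connected open sets, so countably many $V$ suffice for all thickenings.

\pf{Proof of Theorem~\ref{t:main}}
For $E\in\;]a,b[$ let $\Pi_T(E)\subset[t_0,T]$ be the compact set of periods $\le T$ of the periodic orbits on $S_E$, contractible or not. By Lemma~\ref{l:area}, Fubini's theorem and the Borel--Cantelli lemma, for almost every $E$ the $2^{-j}$-neighbourhood of $\Pi_T(E)$ has length $O(2^{-\alpha j})$ for all $\alpha<1$ and all $T$. Moreover, monotone functions are differentiable almost everywhere. So almost every $E$ has the following two properties: all the sets $\Pi_T(E)$ have box dimension zero, and $c_H$ has a finite derivative at $E$. It suffices to show that no such $E$ lies in the closure of $Z^\circ$.

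Fix such an $E$ and a number $T\ge1$. Constants may now depend on both. Embed $U$ in a Euclidean space, and put
\[
D(x)=\min_{t_0\le t\le T}|\gf^t(x)-x|,\qquad \mathcal P=\{x\in S_E\mid D(x)=0\},\qquad\Pi=\Pi_T(E).
\]
We shall give each level near $S_E$ a new thickening, of uniform width, in which no new orbits of period $\le T$ appear.

\step{Step 1. A common period.}
{\it There are a continuous function $\tau>0$ and a locally constant function $\bar\tau$ on $\mathcal P$, with $\frac23\le\bar\tau/\tau\le\frac32$, such that $\tau(x)$ is an integer multiple of every period $t\le T$ of $x$.}

\smallskip
We use Baker's theorem \cite[Theorem 3.1]{Ba}: given finitely many distinct primes $p$, there is $C$ such that $|\sum b_p\log p|\ge B^{-C}$ whenever $B\ge2$ and the $b_p$ are integers, not all zero, with $|b_p|\le B$.

Cover $\log\Pi$ by $N\ge2$ intervals of length $\delta$, where $N=\delta^{-o(1)}$ as $\delta\to0$. Cutting $\log\Pi$ at all gaps longer than $\delta$ gives at most $N$ clusters, each of diameter at most $2N\delta$. Whenever $t,kt\in\Pi$ for an integer $k$, join the cluster of $\log t$ to that of $\log kt$ by an edge with label $\log k$. The reversed edge has label $-\log k$. Note that $k\le T/t_0$.

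Along a path with at most $N$ edges, the sum of the labels differs by at most $4N^2\delta$ from the difference between any point of the last cluster and any point of the first. The sum along a simple cycle therefore has modulus at most $4N^2\delta$. By Baker's theorem it is either zero or of modulus at least $N^{-C}$. For small $\delta$ it must be zero. So the labels are the differences of a function on the set of clusters. We normalize this function to take, on one cluster in each component of the graph, a value belonging to that cluster. After exponentiating we obtain, for small $\delta$, a locally constant function $r$ on $\Pi$ with
\[
r(kt)=k\,r(t)\ \text{ if }t,kt\in\Pi,\qquad\tfrac23\le r(t)/t\le\tfrac32 .
\]

Sort the finitely many values of $r$ into commensurability classes and choose a common integer multiple for each class. Let $\bar r(t)$ be the multiple chosen for the class of $r(t)$. If $x\in\mathcal P$ has period $t\le T$, set $\bar\tau(x)=\bar r(t)$ and $\tau(x)=t\,\bar r(t)/r(t)$. These numbers do not depend on $t$, because every period of $x$ is a multiple of the least one. They are continuous in $x$, because they are continuous on the compact set of such pairs $(x,t)$.

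\step{Step 2. An almost stabilizing form.}
{\it There is a $1$-form $\lambda$ near $S_E$ such that}
\begin{equation}\label{e:lambda}
\tfrac12\le\lambda(X)\le2,\qquad|\iota_Xd\lambda|\le CD .
\end{equation}
This is modelled on the stability of periodic flows, cf.\ \cite{Wa}.

The function $\langle\gf^t(x)-x,X(x)\rangle$ vanishes on the graph of $\tau$, and its $t$-derivative there is $|X|^2>0$. By the implicit function theorem, $\tau$ extends to a smooth function near $\mathcal P$ in $U$ with
\begin{equation}\label{e:tau}
\langle\gf^{\tau(x)}(x)-x,X(x)\rangle=0 .
\end{equation}
We claim that near $\mathcal P$,
\begin{equation}\label{e:OD}
\gf^{\tau(x)}(x)-x=O(D(x)),\qquad X\tau=O(D).
\end{equation}
It is enough to check the first estimate along a sequence $x_j\to x\in\mathcal P$ for which the times $t_j$ realizing $D(x_j)$ converge. Their limit $t$ is a period of $x$, so $\tau(x)=kt$ for an integer $k$. Then $\gf^{kt_j}(x_j)-x_j=O(D(x_j))$. Thus $kt_j$ solves \eqref{e:tau} up to $O(D(x_j))$, and so $kt_j-\tau(x_j)=O(D(x_j))$. The first estimate follows. The second follows from the first by differentiating \eqref{e:tau} along $X$.

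For a Euclidean coordinate function $f$ and an integer $m\ge1$, consider the smooth function
\[
w(x)=\int_0^1f\big(\gf^{u\tau(x)}(x)\big)\,e^{-2\pi imu}\,du .
\]
Differentiating along $X$, integrating by parts and using \eqref{e:OD}, we find
\begin{equation}\label{e:eigen}
Xw=\frac{2\pi im}{\tau}\,w+O(D).
\end{equation}
Orbits are not constant, so at each point of $\mathcal P$ some $w$ is non-zero. Choose finitely many such functions $w_j$, with frequencies $m_j$, that have no common zero on $\mathcal P$. The function $q=\pi\sum m_j|w_j|^2$ satisfies $Xq=O(D)$. Dividing the $w_j$ by $\sqrt q$ therefore preserves \eqref{e:eigen} and makes $q\equiv1$. The form $\lambda_1=\frac12\sum\operatorname{Im}(\bar w_j\,dw_j)$ then satisfies
\[
\lambda_1(X)=\frac1\tau+O(D),\qquad\iota_Xd\lambda_1=-\frac{dq}{\tau}+O(D)=O(D).
\]
Extend $\bar\tau$ to a locally constant function near $\mathcal P$. Then $\bar\tau\lambda_1$ satisfies \eqref{e:lambda} near $\mathcal P$. Patch it with any form $\lambda_0$ with $\lambda_0(X)=1$, using a cut-off function equal to $1$ near $\mathcal P$. Since $D>0$ on $S_E\setminus\mathcal P$, the resulting form satisfies \eqref{e:lambda} near all of $S_E$.

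\step{Step 3. The new thickenings.}
Let $\omega_\eps$ and $\lambda_\eps$ be the restrictions of $\omega$ and $\lambda$ to $S_\eps$. Apply the symplectic neighbourhood theorem with $\eps$ as a parameter. It gives $s_0>0$ and, for all $\eps$ near $E$, symplectic embeddings
\[
\Psi_\eps\colon\big(S_\eps\times\;]-s_0,s_0[\,,\ \omega_\eps+d(s\lambda_\eps)\big)\to V,\qquad\Psi_\eps(x,0)=x,
\]
which depend smoothly on $\eps$. At $s=0$ we have $\partial_s(H\circ\Psi_\eps)=\lambda(X)$. After decreasing $s_0$ we thus have $0<\partial_s(H\circ\Psi_\eps)\le3$.

The form $\omega_\eps$ is non-degenerate on $\ker\lambda_\eps$. So for small $s$ the kernel of $\omega_\eps+s\,d\lambda_\eps$ is spanned by $X_s=X+Y_s$, where $Y_s\in\ker\lambda_\eps$ solves
\[
\iota_{Y_s}(\omega_\eps+s\,d\lambda_\eps)=-s\,\iota_Xd\lambda_\eps\quad\text{on }\ker\lambda_\eps .
\]
By \eqref{e:lambda}, $|Y_s|\le C|s|D$. Suppose that $X_s$ has a periodic orbit of period $t\le T$. Then $t\ge t_0$. Let $x$ be a point of this orbit at which $D$ is largest. Gronwall's inequality gives
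\[
D(x)\le|\gf^t(x)-x|\le C|s|\,D(x),
\]
with $C$ independent of $\eps$ and $s$. We take $s_0<1/C$. Then $D$ vanishes along the orbit, which is therefore an orbit of $X$.

The Hamiltonian vector field of the function $s$ is $X_s/\lambda(X)$. We conclude that for $\eps\in Z^\circ$ near $E$, the function $s$ on the image of $\Psi_\eps$ has no contractible periodic orbit of period $\le T/2$.

\step{Step 4. Conclusion.}
Assume that $E$ lies in the closure of $Z^\circ$. For small $h>0$ pick $\eps\in Z^\circ$ with $|\eps-E|<h$. Let $f$ be a smooth function with $f=0$ on $]-\infty,0]$, $f=Th/3$ on $[h,\infty[$, and $0\le f'\le T/2$. Define $G=f(s)$ on the image of $\Psi_\eps$. Extend $G$ by $0$ to the rest of $\{H<\eps\}$ and by $Th/3$ to the rest of $\{H>\eps\}$. Since $f'\ge0$, we have $f''=0$ wherever $f'=0$. So $G$ is slow by Step~3, and Lemma~\ref{l:cap}\,(iii) gives
\[
c_H(E+4h)-c_H(E-h)\ge Th/3 .
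\]
Hence $c_H'(E)\ge T/15$. As $T$ was arbitrary, this contradicts the choice of $E$.
\proofend

\pf{Proof of Corollary~\ref{c:main}}
By \cite[Theorem 1.1]{Sch}, stably displaceable subsets of tame manifolds have finite $\pi_1$-sensitive Hofer--Zehnder capacity. This gives (i). In (ii), the regular values in the image form an open set of full measure. Near each of them a component of the level is thickened by the function, and (i) applies. Statement (iii) is a case of (i), since twisted cotangent bundles are tame. For the positivity of $d$ see \cite{FS,Sch}.
\proofend

\pf{Proof of Theorem~\ref{t:BC}}
We may replace $\R^{2k}$ by a large torus, and so assume that $M$ is closed. Let $\|\cdot\|$ be the Hofer length of a Hamiltonian. Choose a Hamiltonian $L$ whose time-one map $\gf_L$ displaces $U$.

\step{Step 1.}
{\it Let $F$ have support in $U$ and vanishing Hessian at all its critical points. If $F$ has no non-constant contractible orbit of period $1$, then $\|F\|\le4\|L\|$.}

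\smallskip
Let $\nu$ be the conjugation invariant pseudo-norm induced by $\|\cdot\|$ on the universal cover of the Hamiltonian group. We write $\nu(F)$ for its value on the path generated by $F$. We use the curve shortening argument, see \cite[Section 8.3]{Po}. If $u$ and $v$ are the elements generated by $F/2$ and $L$, then $u^2=(u\,vuv^{-1})(v\,u^{-1}v^{-1}u)$. The first factor is generated by $\frac12(F+F\circ\gf_L^{-1})$, whose summands have disjoint supports. Hence
\begin{equation}\label{e:short}
\nu(F)\le\tfrac12\|F\|+2\|L\| .
\end{equation}

On the other hand, Oh \cite[Theorem II]{Oh} proved that $\nu(G)=\|G\|$ for a Morse function $G$ on a closed symplectic manifold, provided that $G$ has no non-constant contractible orbit of period $1$ and that its linearized flows at the critical points have no non-zero periodic solution of period $\le1$.

Let $G_j\to F$ in $C^\infty$, where the $G_j$ are Morse functions with distinct critical values. Their Hessians at critical points are non-degenerate and tend to zero, so the second condition holds for large $j$. Any sequence $x_j$ of contractible $1$-periodic orbits of $G_j$ subconverges to a critical point of $F$. In a Darboux chart there, Wirtinger's inequality gives $2\pi\|\dot x_j\|_{L^2}\le\|\ddot x_j\|_{L^2}\le o(1)\|\dot x_j\|_{L^2}$, so $x_j$ is eventually constant. Thus $\nu(G_j)=\|G_j\|$ for large $j$. In the limit $\nu(F)=\|F\|$, and the claim follows from \eqref{e:short}.

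\step{Step 2.}
We may assume that $b-a\le1$. Let $z_0<\dots<z_N$ be points of $Z^\circ\cap[a,b]$, and let $J_i=[z_{i-1},z_i]$ have length $\ell_i$. We show that
\begin{equation}\label{e:entropy}
\sum\ell_i\log(1/\ell_i)\le C,
\end{equation}
with $C$ independent of the points.

By Lemma~\ref{l:area} and Fubini's theorem there is $C_1\ge1$ with the following property. Put $r_T=e^{-C_1T}$. For each integer $T\ge1$ there is $\tau_T\in[T,T+1]$ such that the closed $r_T$-neighbourhood of
\[
B_T=\{\eps\mid(\eps,\tau_T)\in\Gamma_{T+1}\}
\]
has length at most $e^{-T}$. Fix $\kappa>0$ such that $b+\kappa\in I$ and all periods on $H^{-1}[b,b+\kappa]$ exceed $t_0$. Choose $T_0$ such that $(T+1)r_T\le\kappa t_0/4$ for $T\ge T_0$.

The intervals with $\ell_i>r_{T_0}$ contribute at most $C_1T_0$ to \eqref{e:entropy}. For the others define $T_i\ge T_0$ by $r_{T_i+1}<\ell_i\le r_{T_i}$, so that $\log(1/\ell_i)\le2C_1T_i$. Those $J_i$ which meet $B_{T_i}$ contribute at most $\sum_T2C_1Te^{-T}$. Call the remaining intervals {\it free}.

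For a free interval choose a smooth function $g_i$ with support in the interior of $J_i$ and $0\le g_i\le\tau_{T_i}$. By $(*)$ we can arrange that $g_i=\tau_{T_i}$ at every $\eps\in J_i$ for which $S_\eps$ carries a contractible orbit of period $\le\tau_{T_i}$, and that $\int g_i\ge T_i\ell_i/2$. Note that $\int g_i\le\kappa t_0/4$. Let $W=\sum\int g_i$.

Going from left to right, give the $g_i$ the sign $+$ until their integrals first add up to at least $W/2$, and the sign $-$ afterwards. The integral of $\sum\pm g_i$ lies in $[0,\kappa t_0/2]$. It therefore equals the integral of a smooth function $g$ supported in $]b,b+\kappa[$ with $0\le g\le t_0$. Let $f$ be the compactly supported primitive of $\sum\pm g_i-g$, and put $F=f\circ H$.

A non-constant contractible $1$-periodic orbit of $F$ on $S_\eps$ would be a contractible orbit of $X$ of period $|f'(\eps)|$. By construction there is none. Moreover, $f''=0$ wherever $f'=0$. Step~1 gives $W/2\le\max F\le4\|L\|$. The free intervals thus contribute at most $4C_1W\le32C_1\|L\|$, and \eqref{e:entropy} is proved.

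\smallskip
The integral of $\log(1/\dist(\cdot,\partial J_i))$ over $J_i$ is $\ell_i\log(1/\ell_i)+O(\ell_i)$. So the integrals over $[a,b]$ of $\log(1/\dist(\cdot,\{a,z_0,\dots,z_N,b\}))$ are uniformly bounded. Let the finite sets increase to a dense subset of $Z^\circ\cap[a,b]$. The theorem follows by monotone convergence.
\proofend

\pf{Proof of Theorem~\ref{t:cantor}}
We may assume that $K\subset I=\;]-1,1[$. The compact sets
\[
K_1=2(K-K)\,\cap\;]-\infty,0],\qquad K_2=2K
\]
lie in $]-4,4[$ and have box dimension zero. Hence $\dist(\cdot,K_i)^{1/j-1}$ is locally integrable for every $j\ge2$. Choose $a_j\in\;]0,2^{-j}]$ so small that, with
\[
\theta(d)=\sum_{j\ge2}a_j\,d^{1/j-1},
\]
both functions $\theta(\dist(\cdot,K_i))$ are locally integrable. The function $\theta$ is decreasing, satisfies $|\theta^{(k)}(d)|\le k!\,\theta(d)/d^k$, and for $x\ge1$ and $\eta>0$,
\begin{equation}\label{e:theta}
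x^{-1}\theta(d)\le\theta(xd)\le x^{-1/2}\theta(d),\qquad1/\theta(d)=O(d^{1-\eta})\ \text{ as }d\to0 .
\end{equation}

\step{Step 1. Traps.}
{\it Let $B$ be $K_1$ or $K_2$, and let $m>0$ be a locally constant function on $\R\setminus B$ with finitely many values. Write $d=\dist(u,B)$. There is a continuous function $\sigma(u,t)$, supported in $]-11,11[\,\times\,]-1,2[$ and smooth outside $B\times[0,1]$, with the following properties.
\begin{itemize}
\item[(a)] Over a neighbourhood of $B\times[0,1]$, the graph $s=\sigma(u,t)$ has the form $u=g(s,t)$ with $g$ smooth, and $dg=0$ at the points above $B\times[0,1]$.
\item[(b)] $\sigma+Cu$ is increasing in $u$ for some $C$.
\item[(c)] For $u\in[-10,10]\setminus B$, the function $Q(u)=\int\partial_u\sigma(u,t)\,dt$ satisfies $m(u)\,\theta(d)\le Q(u)\le13\,m(u)\,\theta(d)$.
\end{itemize}}

We first realize $B$ as the set of critical values of a smooth function, cf.\ \cite{BN}. Let $\phi$ be a primitive of the function which equals $m(u)(\theta(u-u_-)+\theta(u_+-u))$ on each component $]u_-,u_+[$ of $\R\setminus B$, where $\theta(\infty)=0$. Then $\phi$ is an increasing homeomorphism of $\R$, and $m\theta(d)\le\phi'\le2m\theta(d)$.

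We claim that $\gamma=\phi^{-1}$ is smooth and that all its derivatives vanish on $\phi(B)$. The function $w=1/\phi'$ satisfies $|w^{(k)}|\le C_kw/d^k$. So outside $\phi(B)$, with $u=\gamma(s)$ and $d\le1$,
\[
|\gamma^{(k)}(s)|=|(w\,\partial_u)^{k-1}w|\le C_k\,w^kd^{1-k}=O(d^{1/2})\qquad(k\ge1).
\]
Now let $s_1\in\phi(B)$ and $\delta=|\gamma(s)-\gamma(s_1)|$. Then $d\le\delta$ and $|s-s_1|\ge(\min m)\,\delta\,\theta(\delta)$. By \eqref{e:theta}, $\delta=O(|s-s_1|^4)$. It follows inductively that $\gamma,\gamma',\gamma'',\dots$ all have derivative $0$ at $s_1$.

Let $R\ge1$ bound $|\phi|$ on $[-10,10]$, and put $\mu=\min m/(8R)$. Define $\rho(t)\ge0$ by $\mu\int_0^{\rho(t)}\theta=\dist(t,[0,1])$. The argument just given shows that $\rho$ is smooth. Put
\[
g(s,t)=\gamma(s)+\rho(t)\,s,
\]
and let $s=\tilde\sigma(u,t)$ be the solution of $g(s,t)=u$. It lies between $0$ and $\phi(u)$. Set $\sigma=\chi_1(u)\chi_2(t)\,\tilde\sigma$. Here the cut-off functions take values in $[0,1]$, have the required supports, and satisfy $\chi_1=1$ on $[-10,10]$ and $\chi_2=1$ near $[0,1]$. Then (a) and (b) hold, and for $u\in[-10,10]\setminus B$,
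\[
Q(u)=\int\frac{\chi_2(t)\,dt}{\gamma'(\tilde\sigma)+\rho(t)} .
\]
The interval $[0,1]$ contributes $\phi'(u)$, which gives the lower bound in (c). Where $\rho\le d/2R$, the point $\gamma(\tilde\sigma)$ is within $d/2$ of $u$, so the integrand is at most $2m\theta(d/2)\le4m\theta(d)$. These $t$ contribute at most $12m\theta(d)$. By \eqref{e:theta}, the other $t$ contribute at most
\[
2\mu\int_{d/2R}^\infty\frac{\theta(\rho)}\rho\,d\rho\le4\mu\,\theta(d/2R)\le8R\mu\,\theta(d)\le m\theta(d).
\]
This proves (c).

\step{Step 2. The thickening.}
Let $\sigma_1,g_1,Q_1$ be given by Step~1 for $K_1$, with $m=13$ for $u<0$ and $m=1/13$ for $u>0$. Let $\sigma_2,g_2,Q_2$ be given by Step~1 for $K_2$, with $m=1$. On the plane use the symplectic polar coordinates $s=\pi|z|^2/6$ and $t\in\R/6\mathbb Z$. For a large constant $\Lambda$ and $-1\le t\le5$ put
\begin{align*}
p(y,E)&=\Lambda\big(300+50E-(y-E)^2\big),\\
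\sigma(y,t,E)&=p(y,E)+\sigma_1(E-y,t)+\sigma_2(E+y,t-3).
\end{align*}
For $E\in I$ let $\Sigma_E=\{(y,z)\in\R\times\R^2\mid s=\sigma(y,t,E)\}$.

The terms $\sigma_i$ vanish for $|y-E|\ge13$, and $p\ge81\Lambda$ for $|y-E|\le13$. So $\Sigma_E$ is a sphere in $\{|y|<20\}$, given by $s=p$ near its two poles. For $|y|<20$ we have $\partial_Ep\ge8\Lambda$, so $\sigma$ is strictly increasing in $E$ by (b). The spheres $\Sigma_E$ are therefore the levels of a proper function $H$ from an open subset of $\R^3$ to $I$.

Call a point {\it trapped} if the argument of $\sigma_i$ lies in $K_i\times[0,1]$ for $i=1$ or $2$. Near a trapped point the equation of $\Sigma_E$ reads $g_1(s-p,t)=E-y$ or $g_2(s-p,t-3)=E+y$. By (a) and the implicit function theorem, $H$ is smooth there, and $dH=\pm dy$ at the trapped point. At the poles $H$ is smooth with $\partial_yH\ne0$. At all other points it is smooth with $\partial_sH>0$. Thus $H$ is a proper submersion.

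Give $T^4$ the form $dy\wedge dq_1+(dq_2-\sqrt2\,dq_1)\wedge dq_3$, and let $P$ be its product with the standard $T^{2n-6}$. The Hamiltonian vector field $\xi=\partial_{q_1}+\sqrt2\,\partial_{q_2}$ of the local function $y$ has no closed orbit. We regard $H(y,z)$ as a function on an open subset $U$ of $P\times T^2$. To do so we first shrink $y$ and $z$ by a constant factor, which does not affect the argument below. The levels of $H$ form a thickening. It is displaceable, since $U$ lies over a small disc in $T^2$.

\step{Step 3. The closed orbits.}
Along the flow of $H$ the coordinate $y$ is constant, $z$ follows the flow of $H(y,\cdot)$, and the point in $P$ has velocity $\partial_yH\cdot\xi$. So an orbit closes up exactly when $z$ does and the time integral of $\partial_yH$ vanishes. Such an orbit is contractible.

At the poles and at the trapped points, $z$ is at rest and $\partial_yH\ne0$. If $E-y\in K_1$ or $E+y\in K_2$, the circle $\{H(y,\cdot)=E\}$ contains trapped points, and so carries no non-constant periodic motion of $z$. Call the other $y$ between the poles {\it regular}. For regular $y$ the circle is a periodic orbit, and the integral of $\partial_yH$ over one turn is $-\int\partial_y\sigma\,dt$, which equals
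\[
\Delta(y)=12\Lambda\,(y-E)+Q_1(E-y)-Q_2(E+y).
\]
Hence the level $E$ carries a closed characteristic if and only if $\Delta$ vanishes at a regular $y$.

Let $E\in K$ and let $y$ be regular. Then $y\ne E$, since $0\in K_1$. Put $u_1=E-y$, $u_2=E+y$ and $d_i=\dist(u_i,K_i)$. Note that $d_2=\dist(u_1,2E-2K)$ and $0\in2E-2K$. If some $|u_i|$ exceeds $10$, then both exceed $8$. In that case $Q_1$ and $Q_2$ are bounded and $|y-E|>8$, so $\Delta(y)\ne0$ for large $\Lambda$. Otherwise (c) applies.
\begin{itemize}
\item If $y>E$, then $u_1<0$, and a point of $2E-2K$ nearest to $u_1$ lies in $K_1$. So $d_1\le d_2$ and $Q_1\ge13\,\theta(d_1)\ge Q_2$. Thus $\Delta(y)>0$.
\item If $y<E$, then $d_1=u_1\ge d_2$ and $Q_1\le\theta(d_1)\le Q_2$. Thus $\Delta(y)<0$.
\end{itemize}
So the level $E$ carries no closed characteristic.

Let $E\notin K$. Then $\Delta(y)\to+\infty$ as $y\uparrow E$. If $E+y\in K_2$ for some $y<E$, let $y_0$ be the largest such $y$; then $\Delta(y)\to-\infty$ as $y\downarrow y_0$. If not, let $y_0=E-15$; then $\Delta(y_0)<0$. In both cases all points of $]y_0,E[$ are regular, and $\Delta$ vanishes at one of them. Hence $Z=Z^\circ=K$.

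For the standard $T^4$ take $P=T^2$. The vanishing of the integral of $\partial_yH$ is then the condition for a closed orbit to be contractible, and the same argument gives $Z^\circ=K$.
\proofend

\pf{Proof of Theorem~\ref{t:random}}
We construct $\mu$ at random. Let $h_0=1/10$ and $h_{j+1}=h_j^2$. Generation $0$ consists of the interval $[0,h_0]$. Each interval $J$ of generation $j$ receives $\lceil h_j^{-d/3}\rceil$ children. They are chosen independently and uniformly among the closed subintervals of $J$ of length $h_{j+1}$ whose distance to $\partial J$ is at least $h_{j+1}$. Overlaps are allowed. The number $N_{j+1}$ of intervals of generation $j+1$ satisfies
\[
h_j^{-d/3}\le N_{j+1}\le2^{j+1}h_j^{-2d/3}\le Ch_j^{-d}.
\]
Given this tree, let $\mu$ be the law of the limit point of a uniformly chosen branch $J_0\supset J_1\supset\cdots$. For $h_{j+1}\le r\le h_j$ its support is covered by $N_{j+1}\le Cr^{-d}$ intervals of length $r$. So the support has box dimension at most $d$.

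Fix an integer $k\ge36n/d$. Fix also one of the countably many sets $V$, rational numbers $a<b$, and an integer $R$. Let $\mathcal H\subset\mathcal H(V,a,b)$ consist of the functions whose $C^k$-norm on a fixed compact neighbourhood of $\overline V$ is at most $R$. Put $\delta_j=h_j^3$. A $C^k$-bounded family in dimension $2n$ has a $\delta$-net for the uniform norm with at most $\exp(C\delta^{-2n/k})$ elements \cite{KT}. So $\mathcal H$ contains a $\delta_j$-net $\mathcal N_j$ for the uniform norm on $V$ with at most $\exp(Ch_j^{-d/6})$ elements.

For $H\in\mathcal H$, an interval $J=[x,x+h]$ and $\delta\ge0$, put
\[
q_H(J,\delta)=\frac{c_H(x+h+\delta)-c_H(x-\delta)}h .
\]
Let $A_j(H,\delta)$ be the average of $\log(1+q_H(J,\delta))$ over the intervals of generation $j$. Let $\mathbb E_j$ denote expectation over generation $j+1$, given generation $j$.

By Lemma~\ref{l:cap}\,(i), the terms in $A_{j+1}$ lie in $[0,C2^j]$. For $H'\in\mathcal N_j$, Hoeffding's inequality therefore shows that
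\begin{equation}\label{e:hoeff}
A_{j+1}(H',\delta_j)\le\mathbb E_jA_{j+1}(H',\delta_j)+2^{-j}
\end{equation}
fails with probability at most $\exp(-16^{-j}h_j^{-d/3}/C)$. By the Borel--Cantelli lemma, almost surely \eqref{e:hoeff} holds for all large $j$ and all $H'\in\mathcal N_j$. We fix a tree for which this is true for every choice of $V,a,b,R$.

Let $H\in\mathcal H$, and choose $H'\in\mathcal N_j$ within $\delta_j$ of $H$. Applying Lemma~\ref{l:cap}\,(ii) on both sides of \eqref{e:hoeff}, we obtain for large $j$
\[
A_{j+1}(H,0)\le\mathbb E_jA_{j+1}(H,2\delta_j)+2^{-j}.
\]
The $2\delta_j$-neighbourhood of a child $J'$ of $J$ lies in $J$, and $J'$ ranges over an interval of positions of length $h_j-3h_{j+1}$. Since $c_H$ is monotone,
\[
\mathbb E_j\,q_H(J',2\delta_j)\le\frac{h_{j+1}+4\delta_j}{h_{j+1}}\cdot\frac{h_j}{h_j-3h_{j+1}}\;q_H(J,0)=\frac{1+4h_j}{1-3h_j}\;q_H(J,0).
\]
Jensen's inequality now gives $A_{j+1}(H,0)\le A_j(H,0)+Ch_j+2^{-j}$. So the sequence $A_j(H,0)$ is bounded. By Fatou's lemma, $\liminf_jq_H(J_j,0)<\infty$ along almost every branch.

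Finally, let $H$ come from a thickening with $c(U)<\infty$ and $[a,b]\subset I$. Then $H\in\mathcal H$ for some $V$ and $R$. Suppose that a branch converges to a point of $Z^\circ\cap\;]a,b[$, and let $T>0$. By $(*)$, for large $j$ the levels in $J_j$ carry no contractible orbit of period $\le T$. Apply Lemma~\ref{l:cap}\,(iii) to $G=f\circ H$, where $f$ rises from $0$ to $Th_j/2$ across $J_j$ and $0\le f'\le T$. This gives $q_H(J_j,0)\ge T/2$. So $q_H(J_j,0)\to\infty$ along every such branch, and therefore $\mu(Z^\circ\cap\;]a,b[)=0$. Since $[a,b]\subset I$ was any interval with rational end points, $\mu(Z^\circ)=0$.
\proofend

\end{document}
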